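\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\Dr}{D_{\mathrm{ret}}}
\newcommand{\Da}{D_{\mathrm{adv}}}
\DeclareMathOperator{\curl}{curl}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Decay of bound motions of point charges via $C^1$-prolongations:\\ the instability of the classical atom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the instability of the classical atom for point charges in three dimensions which interact through their retarded fields. The equations of motion have state-dependent delays, and are taken either without self-force (Synge) or with it (Lorentz--Dirac). In both models we follow a Kepler ellipse of large angular momentum through its whole radiative lifetime, until the distance is a fixed multiple of the classical radius. We prove the predicted laws for the angular momentum, the eccentricity and the lifetime, with error bounds. The main tool is a Lipschitz estimate between two $C^1$-prolongations of one datum, of which only one has to be smooth. For the Lorentz--Dirac equations we also prove, without any smallness assumption, that two charges have no bound motion, and that a bound motion of $N$ charges in a bounded region tends to the set of electrostatic equilibria.
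\end{abstract}

\tableofcontents

\section{Introduction}

A point charge responds to the position, velocity and acceleration which the other charges had on its backward light cone. The motion of $N$ charges $q_i \ne 0$ with masses $m_i > 0$ is therefore governed by a delay differential equation (DDE) with state-dependent delays. In Gaussian units with speed of light $1$, it reads
\begin{equation}\label{eq:main}
 a_i - \tau_i \gamma_i^{-2} \frac{d}{dt}\bigl(\gamma_i^3 a_i\bigr) = \F_i
 := \frac{q_i}{m_i\gamma_i} \sum_{j \ne i} \bigl( E_j + v_i \times B_j - (v_i \cdot E_j) v_i \bigr),
 \qquad \tau_i := \frac{2\sigma q_i^2}{3m_i}.
\end{equation}
Here $v_i = \dot{x}_i$, $a_i = \ddot{x}_i$, $\gamma_i = (1 - |v_i|^2)^{-1/2}$, and $E_j, B_j$ are the retarded Li\'enard--Wiechert fields of the $j$-th charge at $(t, x_i(t))$. For $\sigma = 0$ these are \textit{Synge's equations} \cite{Synge}. For $\sigma = 1$ they are the \textit{Lorentz--Dirac equations} \cite{Dirac}, in the three-vector form found in \cite{Spohn}.

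Our aim is to prove for \eqref{eq:main} the assertion from which Bohr \cite{Bohr} started: classical charges cannot keep their orbits. It consists of two problems.
\begin{description}
\item[(P1)] Does a Kepler orbit of two opposite charges spiral inward at the predicted rate?
\item[(P2)] Can finitely many charges remain in bound motion forever?
\end{description}

\medskip

We first recall what is known. The expected answer to (P1) is classical. Synge \cite{Synge} found a slow degeneration of the orbit for $\sigma = 0$ by formal successive approximations. For $\sigma = 1$, Landau \& Lifshitz \cite[\S 75]{LL} computed the lifetime by averaging the dipole radiation over a Kepler ellipse. Neither computation is a proof.

The rigorous theory of \eqref{eq:main} began with Driver's work on a line \cite{Driver63}. It has mainly concerned existence, uniqueness and the number of degrees of freedom; see Eder \cite{Eder}, Zhdanov \cite{Zhdanov}, Bauer, Deckert \& D\"urr \cite{BDD}, and Deckert \& Hinrichs \cite{DH}. Chicone et al.\ \cite{Chicone} discuss radiation damping as an effect of small delays. The result closest to (P1) is due to Kunze \& Spohn \cite{KS}. For rigid extended charges they justify the equations with radiation reaction on the time scale of a Kepler period. On that scale the orbit does not shrink appreciably.

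Concerning (P2), Komech \& Spohn \cite{KoS} proved relaxation for \textit{one} extended charge under a Wiener condition. De Luca \cite{DeLuca} argued that bounded two-body orbits without far fields must have discontinuous velocities. We know of no earlier solution of (P1) or (P2) for \eqref{eq:main}. The obstacles are the following.
\begin{itemize}
\item The prediction in (P1) comes from a Taylor expansion in the delay. Synge's equations are neutral and do not smooth their solutions, so the derivatives in that expansion need not exist.
\item An orbit of angular momentum $h_0$ lives for a number of revolutions of order $h_0^3$. Its conservative relativistic corrections are larger than the damping.
\item In (P2) there is no small parameter, and the radiation fields of different charges interfere.
\end{itemize}

\medskip

We remove the first obstacle with a comparison which resembles an idea of Nishiguchi \cite{Nishiguchi}. A functional with state-dependent delay is usually not Lipschitz continuous on any neighborhood. He showed that, for well-posedness, it is enough to compare $C^1$-\textit{prolongations} of one and the same datum. Such a curve is the solution of the trivial equation $\dot{x} = v$ plus a correction which starts with zero value and zero derivative. His condition is related to the almost local Lipschitz condition of Mallet-Paret, Nussbaum \& Paraskevopoulos \cite{MNP}.

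We make our comparison at every instant, backward in time, and for a different purpose. In his terminology, the recent past of a charge is a backward $C^1$-prolongation of its present position and velocity. We compare it first with the trivial prolongation and then with a cubic one. The Lipschitz estimate needs smoothness of only one of the two curves, so only a polynomial is ever expanded.

\medskip

We now state the results. For two opposite charges put $M = m_1 + m_2$ and $\mu = m_1m_2/M$, and choose the unit of length so that $q_1q_2 = -\mu$. This unit is the classical radius of the pair. Let $r$ be the distance, $h$ the angular momentum per unit reduced mass, $e$ the Kepler eccentricity, $\vartheta$ the angle traversed, and $U$ the velocity of the center of mass. A subscript $0$ denotes the value at $t = 0$. A motion is \textit{$K$-tame} if $|v_i| \le 1/2$ and $r^2|a_i| \le K$. Put
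\begin{equation}\label{eq:lambda}
 \lambda := \frac{2\mu}{3} \left[ \sigma \left( \frac{q_1^2}{m_1^2} + \frac{q_2^2}{m_2^2} \right) - \frac{2q_1q_2}{m_1m_2} \right] > 0.
\end{equation}
Section~\ref{sec:formulation} contains the precise definitions.

\medskip
\textbf{$\bullet$ The inward spiral:} The first theorem answers (P1).

\begin{Theorem}\label{thm:spiral}
Let $N = 2$, $q_1q_2 < 0$, $\sigma \in \{0, 1\}$ and $0 \le e_* < 1$, and let $K$ be sufficiently large. Then there are $h_*, C > 0$ such that the following hold for every $K$-tame history with $h_0 > h_*$, $e_0 \le e_*$ and $|U_0| \le K/h_0$.
\begin{enumerate}
\item[\emph{(a)}] As long as $h \ge h_*$, every $K$-tame solution with this history satisfies
\begin{gather}
 \bigl| h^3 - h_0^3 + 3\lambda\vartheta \bigr| \le Ch_0^2, \qquad
 \bigl| e^2 - e_0^2 (h/h_0)^3 \bigr| \le \frac{C}{h}, \qquad
 |U - U_0| \le \frac{C}{h^2}, \label{eq:laws} \\
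 \left| t - \frac{1}{\lambda} \int_{h}^{h_0} \frac{y^5 \, dy}{\bigl(1 - e_0^2 (y/h_0)^3\bigr)^{3/2}} \right| \le Ch_0^5. \label{eq:time}
\end{gather}
\item[\emph{(b)}] There is a $K$-tame solution with this history which exists until a first time $T < \infty$ with $h(T) = h_*$. Every such solution satisfies $r(T) \le C$ and
\[
 \left| T - \frac{2h_0^6}{3\lambda \sqrt{1 - e_0^2} \, \bigl(1 + \sqrt{1 - e_0^2}\bigr)^2} \right| \le Ch_0^5.
\]
\item[\emph{(c)}] If $\sigma = 0$, every solution with this history, tame or not, coincides with the one in \emph{(b)} where both are defined.
\end{enumerate}
\end{Theorem}

For $\sigma = 1$, tameness excludes the well-known runaway solutions, and the leading terms are those of \cite[\S 75]{LL}. The final distance is bounded independently of the initial one.

\medskip
\textbf{$\bullet$ Bound motions:} A solution on $[0, \infty)$ is called \textit{bound} if its speeds are bounded away from $1$, its accelerations are bounded, and all mutual distances stay between two positive constants. The second theorem answers (P2) for the Lorentz--Dirac equations. Masses and charges are arbitrary, and nothing is assumed to be small.

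\begin{Theorem}\label{thm:bound}
Let $\sigma = 1$.
\begin{enumerate}
\item[\emph{(a)}] For $N = 2$ there is no bound solution.
\item[\emph{(b)}] Let $N \ge 2$. If a bound solution stays in a bounded subset of $\R^3$, then $v_i(t) \to 0$ and $a_i(t) \to 0$ as $t \to \infty$. Every accumulation point $(p_1, \dots, p_N)$ of the positions satisfies
\[
 \sum_{j \ne i} q_j \frac{p_i - p_j}{|p_i - p_j|^3} = 0 \qquad (1 \le i \le N).
\]
In particular, every periodic solution is at rest.
\end{enumerate}
\end{Theorem}

Equilibria do occur, for example with charges $4, -1, 4$ at equal spacing on a line. The proof of Theorem~\ref{thm:bound} follows the scheme of \cite{KoS}: the radiated energy is finite, so limit motions do not radiate. The main step is to determine the non-radiating motions of several charges.

The results have the following limits. We do not compute $h_*$, and Theorem~\ref{thm:spiral} says nothing after the time $T$. In particular we do not claim a collision, which is not to be expected for $\sigma = 1$ (cf.\ Marino \cite{Marino}). Uniqueness is not claimed for $\sigma = 1$. Bound motions in strong fields are not excluded for $\sigma = 0$.

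\medskip

Section~\ref{sec:formulation} fixes the setting. Section~\ref{sec:Lip} contains the Lipschitz estimate and reduces the DDE to an ordinary differential equation with a remainder. Sections~\ref{sec:mechanism} and \ref{sec:existence} prove Theorem~\ref{thm:spiral}, and Section~\ref{sec:bound} proves Theorem~\ref{thm:bound}. Appendix~\ref{ap:proof} computes the field of a cubic curve.

\subsubsection*{Notation}
When $N = 2$, the index $j$ denotes the charge other than $i$. We write $f \asymp g$ if $f = O(g)$ and $g = O(f)$. The Minkowski product is $\langle (t, x), (t', x') \rangle = tt' - x \cdot x'$, and $S^2$ is the unit sphere.

\section{Formulation and notions}\label{sec:formulation}

\subsection{Retarded times and fields}

Let $y$ be a curve with speed at most $\beta < 1$, and let $(t, p)$ be an event outside its world line. The function $\theta \mapsto \theta + |p - y(\theta)|$ increases with slope at least $1 - \beta$. Hence there is a unique \textit{retarded time} $s$ with $t - s = |p - y(s)| =: R$. With $\nu = (p - y(s))/R$ and $w = \dot{y}(s)$, the fields of a charge $q$ moving along $y$ are
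\begin{equation}\label{eq:LW}
 E = q \frac{(1 - |w|^2)(\nu - w)}{R^2 (1 - \nu \cdot w)^3} + q \frac{\nu \times ((\nu - w) \times \ddot{y}(s))}{R (1 - \nu \cdot w)^3},
 \qquad B = \nu \times E.
\end{equation}
They are derived from the potentials $(\phi, A) = q(1, w)/(R(1 - \nu \cdot w))$. If $p = x_i(t)$ and $y = x_j$, where both speeds are at most $\beta$, then with $r = |x_i(t) - x_j(t)|$
\begin{equation}\label{eq:geometry}
 \frac{r}{1 + \beta} \le R \le \frac{r}{1 - \beta}, \qquad
 |x_i(s) - x_j(s)| \ge (1 - \beta) R, \qquad
 \dot{s} = \frac{1 - \nu \cdot v_i(t)}{1 - \nu \cdot v_j(s)}.
\end{equation}
The first two statements follow from the triangle inequality, and the third by differentiation.

\subsection{Solutions}

\begin{definition}
Let $J = (-\infty, T]$ or $J = \R$. A \textit{motion} on $J$ is a family of curves $x_i \colon J \to \R^3$ with locally Lipschitz velocities, with $\sup |v_i| < 1$, and without collisions. A motion on $(-\infty, 0]$ is a \textit{history}. A motion is a \textit{solution} on $J \cap [0, \infty)$ if \eqref{eq:main} holds almost everywhere there. For $\sigma = 1$ we require $a_i$ to be locally absolutely continuous on that interval.
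\end{definition}

No compatibility condition is imposed at $t = 0$. Statements about accelerations are meant outside a null set. This is harmless, since $t \mapsto s$ is bi-Lipschitz by \eqref{eq:geometry}.

For $\sigma = 1$ put $b_i = \gamma_i^3 a_i$. Then \eqref{eq:main} becomes $b_i - \tau_i\gamma_i \dot{b}_i = \gamma_i^3 \F_i$, and so for $t \le t_1$
\begin{equation}\label{eq:average}
 b_i(t) = \int_t^{t_1} k_i(t, t') \, (\gamma_i^3 \F_i)(t') \, dt' + \exp\Bigl( -\int_t^{t_1} \frac{d\theta}{\tau_i\gamma_i} \Bigr) b_i(t_1),
\end{equation}
where
\[
 k_i(t, t') := \frac{1}{\tau_i\gamma_i(t')} \exp\Bigl( -\int_t^{t'} \frac{d\theta}{\tau_i\gamma_i} \Bigr).
\]
For a motion on $\R$, $k_i(t, \cdot)$ is an exponentially decaying probability density on $[t, \infty)$.

\subsection{Kepler elements}

In this subsection and in Sections~\ref{sec:Lip}--\ref{sec:existence}, let $N = 2$ and $Q := q_1q_2 = -\mu$. Put
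\begin{gather*}
 X = x_1 - x_2, \quad r = |X|, \quad n = X/r, \quad V = v_1 - v_2, \quad U = (m_1v_1 + m_2v_2)/M, \\
 h = |X \times V|, \quad \E = \tfrac12 |V|^2 - 1/r, \quad e^2 = 1 + 2\E h^2, \quad \vartheta(t) = \int_0^t \frac{h}{r^2}.
\end{gather*}
The quantities $\xi = h^2/r - 1$ and $\zeta = h\dot{r}$ satisfy $\xi^2 + \zeta^2 = e^2$. Hence for $e < 1$
\begin{equation}\label{eq:ellipse}
 \frac{h^2}{1 + e} \le r \le \frac{h^2}{1 - e}, \qquad |V| \le \frac{1 + e}{h}.
\end{equation}
The Coulomb acceleration, its first relativistic correction, and the primitive of the damping force are
\begin{align*}
 \alpha_i &= \frac{Q (x_i - x_j)}{m_i r^3}, \\
 \delta_i &= \Bigl( \tfrac12 |v_j|^2 - \tfrac12 |v_i|^2 - v_i \cdot v_j - \tfrac32 (n \cdot v_j)^2 + \frac{Q}{m_j r} \Bigr) \alpha_i - (\alpha_i \cdot v_i)(v_i - v_j), \\
 d_i &= \tfrac23 q_i (q_j\alpha_j + \sigma q_i\alpha_i).
\end{align*}
From these definitions and \eqref{eq:lambda},
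\begin{equation}\label{eq:d}
 \alpha_1 - \alpha_2 = -\frac{X}{r^3}, \qquad
 \frac{d_1}{m_1} - \frac{d_2}{m_2} = -\lambda \frac{X}{r^3}, \qquad
 \sum_i \alpha_i \cdot d_i = \frac{\lambda\mu}{r^4}.
\end{equation}

\begin{example}
A straight-line history with speeds at most $1/2$ is $K$-tame for every $K$. A Kepler history with speeds at most $1/2$ is $K$-tame for $K \ge 1$. For $\sigma = 1$, $q_1 = -q_2$ and a heavy nucleus, $\lambda$ is close to $2/3$. The lifetime of a circular orbit in Theorem~\ref{thm:spiral} is then close to the familiar value $r_0^3/4$. For $\sigma = 0$ it is longer by the factor $M^2/(2m_1m_2)$.
\end{example}

\section{Lipschitz condition about prolongations}\label{sec:Lip}

This section expresses the accelerations by the present positions and velocities, up to a remainder which is smaller than the damping.

\subsection{Comparison of two prolongations}

\begin{lemma}\label{lem:Lip}
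Let $y, \tilde{y} \colon [t - 2r, t] \to \R^3$ have the same position and velocity at $t$, and let $|p - y(t)| = r$. Suppose that
(i) both speeds are at most $1/2$,
(ii) both accelerations are at most $1/r$, and
(iii) $\ddot{\tilde{y}}$ is $r^{-2}$-Lipschitz continuous.
If $|\ddot{y} - \ddot{\tilde{y}}| \le \varepsilon$, then the fields \eqref{eq:LW} of $y$ and $\tilde{y}$ at $(t, p)$ differ by at most $C|q|\varepsilon/r$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
By scaling we may take $r = 1$ and $t = 0$. The retarded times $s, \tilde{s}$ lie in $[-2, -2/3]$. The difference $y - \tilde{y}$ vanishes at $0$ together with its derivative, so $|y - \tilde{y}| \le 2\varepsilon$ and $|\dot{y} - \dot{\tilde{y}}| \le 2\varepsilon$. The function defining the retarded time has slope at least $1/2$. Thus $|s - \tilde{s}| \le 4\varepsilon$.

Compare $y$ with $\tilde{y}$ at the time $s$, and then move from $s$ to $\tilde{s}$ along $\tilde{y}$. This gives
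\[
 |y(s) - \tilde{y}(\tilde{s})| \le 4\varepsilon, \qquad
 |\dot{y}(s) - \dot{\tilde{y}}(\tilde{s})| \le 6\varepsilon, \qquad
 |\ddot{y}(s) - \ddot{\tilde{y}}(\tilde{s})| \le 5\varepsilon.
\]
The fields are Lipschitz functions of these three arguments on the compact set where $2/3 \le R \le 2$, $|w| \le 1/2$ and $|\ddot{y}| \le 1$.
\end{proof}

The next lemma is the classical slow-motion expansion (cf.\ \cite[\S\S 65, 75]{LL}), restricted to cubic curves. Its proof is in Appendix~\ref{ap:proof}.

\begin{lemma}\label{lem:cubic}
Let $\tilde{y}(t + \theta) = y_0 + w\theta + \frac12 g\theta^2 + \frac16 g'\theta^3$ and $p - y_0 = rn$ with $|n| = 1$. Suppose that $|w| \le C_1\eta$, $r|g| \le C_1\eta^2$ and $r^2|g'| \le C_1\eta^3$. If $\eta$ is small in terms of $C_1$, the fields of $\tilde{y}|_{[t - 2r, t]}$ at $(t, p)$ satisfy
\begin{align*}
 E/q &= \frac{n}{r^2} \Bigl( 1 + \tfrac12 |w|^2 - \tfrac32 (n \cdot w)^2 \Bigr) - \frac{g + (n \cdot g) n}{2r} + \tfrac23 g' + O(\eta^4/r^2), \\
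 B/q &= \frac{w \times n}{r^2} + O(\eta^3/r^2),
\end{align*}
with constants depending only on $C_1$.
\end{lemma}

\subsection{Reduction of the equations}

\begin{proposition}\label{prop:reduction}
Let $K, C_1 > 0$, and let $x$ be a $K$-tame solution on $[0, T]$. Consider the times $t$ at which $r = r(t)$ is large, $|v_i(t)| \le C_1 r^{-1/2}$, and $[t - 3r, t + 2r] \subset [0, T]$. At almost all of them,
\begin{equation}\label{eq:reduced}
 a_i = \alpha_i + \delta_i + \dot{d}_i/m_i + O(r^{-4}).
\end{equation}
The threshold for $r$ and the constant depend only on $K$, $C_1$, the masses and the charges.
\end{proposition}

\begin{proof}
Put $\eta = r^{-1/2}$.

\medskip
\textbf{Step 1. Rough bounds.}
While the distance stays above $r/2$, tameness gives $|v_i(t') - v_i(t)| \le 4K|t' - t|/r^2$. A continuity argument then shows that on $[t - 6r, t + 2r]$
\[
 r(t') = r(1 + O(\eta)), \qquad v_i = O(\eta), \qquad a_i = O(\eta^4).
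\]
Consequently, on this interval,
\begin{equation}\label{eq:sizes}
 \alpha_i = O(\eta^4), \qquad \dot{\alpha}_i = O(\eta^7), \qquad \ddot{\alpha}_i = O(\eta^{10}), \qquad \dot{\delta}_i = O(\eta^9).
\end{equation}
Let $\sigma = 1$ and $t' \in [t - 3r, t + r]$. Since $\gamma_i = 1 + O(\eta^2)$, the kernel $k_i(t', \cdot)$ on $[t', t' + r]$ has mass $1 + O(\eta^8)$. Its first moment about $t'$ is $\tau_i + O(\eta^2)$, and its second moment is $O(1)$. The last term of \eqref{eq:average}, taken on this interval, is exponentially small in $r$.

\medskip
\textbf{Step 2. The trivial prolongation.}
For $t' \in [t - 3r, t + 2r]$, compare $x_j$ with its tangent line at $t'$. Lemma~\ref{lem:Lip} applies with $\varepsilon = O(\eta^4)$, so the fields differ by $O(\eta^6)$. Lemma~\ref{lem:cubic} with $g = g' = 0$ now gives $\F_i(t') = \alpha_i(t') + O(\eta^6)$. We conclude that
\begin{equation}\label{eq:first}
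 a_i = \alpha_i + O(\eta^6) \qquad \text{on } [t - 3r, t + r].
\end{equation}
This is immediate for $\sigma = 0$. For $\sigma = 1$ it follows from \eqref{eq:average} and Step 1.

\medskip
\textbf{Step 3. The cubic prolongation.}
For $t' \in [t, t + r]$, let $\tilde{y}$ be the cubic with the position and velocity of $x_j$ at $t'$, and with $g = \alpha_j(t')$ and $g' = \dot{\alpha}_j(t')$. By \eqref{eq:sizes} and \eqref{eq:first}, on $[t' - 2r(t'), t']$ we have
\[
 a_j - \ddot{\tilde{y}} = O(\eta^6) + O(\eta^{10} r^2) = O(\eta^6).
\]
By Lemma~\ref{lem:Lip}, the fields of $x_j$ and $\tilde{y}$ differ by $O(\eta^8)$. Insert Lemma~\ref{lem:cubic} into $\F_i$. Using $\gamma_i^{-1} = 1 - \frac12|v_i|^2 + O(\eta^4)$, $\alpha_j \parallel n$ and $m_j\alpha_j = -m_i\alpha_i$, we obtain
\[
 \F_i = f_i + O(\eta^8) \quad \text{on } [t, t + r], \qquad f_i := \alpha_i + \delta_i + \frac{2Q}{3m_i} \dot{\alpha}_j.
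\]
For $\sigma = 0$ this is \eqref{eq:reduced}.

\medskip
\textbf{Step 4. The self-force.}
Let $\sigma = 1$. By \eqref{eq:sizes}, the derivative of $\gamma_i^3 f_i - \alpha_i$ is $O(\eta^9)$. Hence for $0 \le \theta \le r$
\[
 (\gamma_i^3 f_i)(t + \theta) = (\gamma_i^3 f_i)(t) + \theta \dot{\alpha}_i(t) + O\bigl(\eta^9 (\theta + \theta^2)\bigr).
\]
Now \eqref{eq:average} and the moments from Step 1 give $a_i(t) = f_i(t) + \tau_i\dot{\alpha}_i(t) + O(\eta^8)$. This is \eqref{eq:reduced}.
\end{proof}

\section{Mechanism of the decay}\label{sec:mechanism}

Here we prove Theorem~\ref{thm:spiral}(a). Put $e_1 = (1 + e_*)/2$. We consider a $K$-tame solution on an interval $[0, t_*]$ on which
\begin{equation}\label{eq:regime}
 h \ge h_*, \qquad e \le e_1, \qquad |U| \le 2K/h.
\end{equation}
The number $h_*$ is large. The constants in $O(\cdot)$ depend on $K$, $e_*$, the masses and the charges, but not on $h_*$, $h_0$ or $t_*$. Put $\eta = 1/h$. By \eqref{eq:ellipse},
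\[
 r \asymp \eta^{-2}, \qquad v_i = O(\eta), \qquad \dot{\vartheta} \asymp \eta^3.
\]
In particular $|\dot{r}| \le 1/10$. Therefore Proposition~\ref{prop:reduction} applies, with remainder $O(\eta^8)$, on
\[
 I := [\, 5r_0, \; t_* - 5r(t_*) \,].
\]
The two lemmas below are statements on $I$.

\subsection{Balance laws}

\begin{lemma}\label{lem:balance}
There are smooth functions $H_1 = h + O(\eta)$, $\E_1 = \E + O(\eta^4)$ and $P = MU + O(\eta^3)$ of $(X, v_1, v_2)$ such that
\[
 \dot{H}_1 = -\frac{\lambda h}{r^3} + O(\eta^6), \qquad
 \dot{\E}_1 = -\frac{\lambda}{r^4} + O(\eta^9), \qquad
 \dot{P} = O(\eta^8).
\]
Moreover, $\dot{h} = O(\eta^4)$.
\end{lemma}

\begin{proof}
Take the vector product of $X$ with $a_1 - a_2$. By \eqref{eq:reduced} and \eqref{eq:d},
\[
 \dot{h} = -(v_1 \cdot \alpha_1 + v_2 \cdot \alpha_2) h - \lambda h/r^3 + O(\eta^6).
\]
Thus $\dot{h} = O(\eta^4)$, and $H_1 := (1 + \frac12|v_1|^2 + \frac12|v_2|^2) h$ has the required derivative.

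For the other two functions we use Darwin's Lagrangian \cite{Darwin}
\[
 L = \sum_i m_i \bigl( \tfrac12 |v_i|^2 + \tfrac18 |v_i|^4 \bigr) - \frac{Q}{r} + \frac{Q}{2r} \bigl( v_1 \cdot v_2 + (n \cdot v_1)(n \cdot v_2) \bigr).
\]
Its Euler--Lagrange expressions $\Lambda_i = \frac{d}{dt} \partial_{v_i} L - \partial_{x_i} L$ are
\begin{align*}
 \Lambda_i = {} & m_i \bigl[ (1 + \tfrac12|v_i|^2) a_i + (v_i \cdot a_i) v_i \bigr] + \frac{Q}{2r} \bigl( a_j + (n \cdot a_j) n \bigr) \\
 & - m_i \bigl[ \bigl( 1 + \tfrac12|v_j|^2 - \tfrac32 (n \cdot v_j)^2 \bigr) \alpha_i + v_i \times (v_j \times \alpha_i) \bigr].
\end{align*}
Inserting \eqref{eq:reduced} gives $\Lambda_i = \dot{d}_i + O(\eta^8)$. Since $L$ is autonomous and translation invariant, the quantities
\begin{align*}
 E_D &= \sum_i v_i \cdot \partial_{v_i} L - L = \tfrac12 M|U|^2 + \mu\E + O(\eta^4), \\
 P_D &= \sum_i \partial_{v_i} L = MU + O(\eta^3)
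\end{align*}
have the derivatives $\sum_i v_i \cdot \Lambda_i$ and $\sum_i \Lambda_i$. Put
\[
 P := P_D - d_1 - d_2, \qquad
 \mu\E_1 := E_D - \sum_i v_i \cdot d_i - \frac{|P|^2}{2M}.
\]
Then $\dot{P} = O(\eta^8)$ and $\mu\dot{\E}_1 = -\sum_i a_i \cdot d_i + O(\eta^9)$. The last identity in \eqref{eq:d} finishes the proof.
\end{proof}

\subsection{Averaging}

\begin{lemma}\label{lem:averaging}
There are smooth functions $H = h + O(\eta)$, $G = e^2 + O(\eta^2)$ and $\Psi = O(1)$ of $(X, v_1, v_2)$ such that
\begin{gather*}
 \dot{H} = -\lambda H^{-2} \dot{\vartheta} + O(\eta^6), \qquad
 \dot{G} = -3\lambda G H^{-3} \dot{\vartheta} + O(\eta^7), \\
 \dot{\Psi} = \dot{\vartheta} - (1 - e^2)^{3/2} h^{-3} + O(\eta^5).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:reduced} and the definition of $\E$,
\[
 \ddot{r} = \frac{h^2}{r^3} - \frac{1}{r^2} + O(\eta^6), \qquad
 \dot{r}^2 = 2\E + \frac{2}{r} - \frac{h^2}{r^2}.
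\]
Hence $\frac{d}{dt}(\dot{r}/r) = 2h^2/r^4 - 3/r^3 - 2\E/r^2 + O(\eta^8)$. With $\dot{h} = O(\eta^4)$ and $\dot{\vartheta} = h/r^2$, it follows that
\begin{align*}
 \frac{d}{dt} \frac{\dot{r}}{h} &= \frac{h}{r^3} - \frac{\dot{\vartheta}}{h^2} + O(\eta^7), \\
 \frac{d}{dt} \Bigl( \frac{\dot{r}}{2h^2 r} + \frac{3\dot{r}}{2h^4} \Bigr) &= \frac{1}{r^4} - \frac{2 + e^2}{2h^5} \dot{\vartheta} + O(\eta^{10}).
\end{align*}
Put
\[
 H := H_1 + \lambda \frac{\dot{r}}{h}, \qquad
 \E_2 := \E_1 + \lambda \Bigl( \frac{\dot{r}}{2h^2 r} + \frac{3\dot{r}}{2h^4} \Bigr), \qquad
 G := 1 + 2\E_2 H^2.
\]
Lemma~\ref{lem:balance} gives the formula for $\dot{H}$. It also gives
\[
 \dot{G} = 2H^2\dot{\E}_2 + 4\E_2 H \dot{H} = -\lambda \bigl[ (2 + e^2) + 2(e^2 - 1) \bigr] h^{-3} \dot{\vartheta} + O(\eta^7),
\]
which is the formula for $\dot{G}$.

For $\Psi$ we take Kepler's equation of the center, that is, the true anomaly minus the mean anomaly:
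\[
 \Psi := 2\arctan \frac{\zeta}{1 + \sqrt{1 - e^2} + \xi} + \frac{\sqrt{1 - e^2} \, \zeta}{1 + \xi}.
\]
It is smooth on the disc $e^2 = \xi^2 + \zeta^2 < 1$, and
\[
 (\xi\partial_\zeta - \zeta\partial_\xi)\Psi = 1 - (1 - e^2)^{3/2} (1 + \xi)^{-2}.
\]
The claim follows from $\dot{\xi} = -\zeta\dot{\vartheta} + O(\eta^5)$, $\dot{\zeta} = \xi\dot{\vartheta} + O(\eta^5)$ and $\dot{\vartheta} = (1 + \xi)^2 h^{-3}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:spiral}(a)}]
We first prove \eqref{eq:laws} and \eqref{eq:time} at $t_*$ under the assumption \eqref{eq:regime}.

\medskip
\textbf{Step 1. The two ends.}
On an interval of length $O(r)$ we use only tameness. It gives $\dot{h} = O(\eta^2)$, $\dot{\E} = O(\eta^5)$ and $\dot{U} = O(\eta^4)$. So $h$, $e^2$, $U$ and $\vartheta$ change by $O(1)$, $O(\eta)$, $O(\eta^2)$ and $O(\eta)$, respectively. These changes, and the elapsed time, are within the errors allowed in \eqref{eq:laws} and \eqref{eq:time}. This disposes of $[0, t_*] \setminus I$. If $I$ is empty, then $t_* \le 20r_0$ and the estimates are proved.

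\medskip
\textbf{Step 2. The elements.}
On $I$ we have $\dot{H} = -\lambda H^{-2} \dot{\vartheta} \, (1 + O(1/H)) < 0$. In particular
\begin{equation}\label{eq:monotone}
 h \le h_0 + O(1) \qquad \text{on } [0, t_*].
\end{equation}
With $H$ as the independent variable, Lemmas~\ref{lem:balance} and \ref{lem:averaging} become
\[
 \frac{d\vartheta}{dH} = -\frac{H^2}{\lambda} + O(H), \qquad
 \frac{d}{dH} \frac{G}{H^3} = O(H^{-5}), \qquad
 \frac{dP}{dH} = O(H^{-3}).
\]
At the left end of $I$ we have $H = h_0 + O(1)$, $G = e_0^2 + O(1/h_0)$ and $P = MU_0 + O(h_0^{-2})$. Integration from there gives \eqref{eq:laws} throughout $I$. By Step 1 it also holds at $t_*$.

\medskip
\textbf{Step 3. The time.}
Put $S(y) = y^3 (1 - e_0^2 (y/h_0)^3)^{-3/2}$. By \eqref{eq:monotone}, $S$ is evaluated only where the bracket is bounded away from $0$. By \eqref{eq:laws} and the formula for $\dot{\Psi}$,
\[
 1 = S(H) (\dot{\vartheta} - \dot{\Psi}) + O(H^2) \dot{\vartheta}.
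\]
Integrate this over $I$. By Step 2, the terms with $\dot{\vartheta}$ contribute
\[
 \lambda^{-1} \int_{h(t_*)}^{h_0} y^2 S(y) \, dy + O(h_0^5).
\]
Since $\Psi$ is bounded and $H$ is monotone, integration by parts shows that the term with $\dot{\Psi}$ contributes $O(h_0^3)$. This proves \eqref{eq:time}.

\medskip
\textbf{Step 4. Removal of the assumption.}
By \eqref{eq:laws} and \eqref{eq:monotone},
\[
 e^2 \le e_*^2 + O(1/h_*), \qquad h|U| \le K + O(1/h_*).
\]
For large $h_*$, the second and third inequalities in \eqref{eq:regime} are therefore strict at $t_*$. They are strict at $t = 0$ as well. By continuity, \eqref{eq:regime} holds as long as $h \ge h_*$.
\end{proof}

\section{Existence and uniqueness}\label{sec:existence}

\subsection{Existence}

Suppose that $|v_i| \le 1/2$ and $r^2|a_i| \le K$ at all times. By \eqref{eq:LW} and \eqref{eq:geometry}, we have $r^2|\F_i| \le C_0 (1 + 9K/r)$, where $C_0$ depends only on the masses and charges. In Theorem~\ref{thm:spiral} we take $K \ge 8C_0$. Then
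\begin{equation}\label{eq:selfmap}
 r^2 |\F_i| \le K/4 \qquad \text{whenever } r \ge 9K.
\end{equation}

\begin{fact}[Schauder--Tychonoff, see \cite{GD}]
A continuous map of a nonempty compact convex subset of a Hausdorff locally convex space into itself has a fixed point.
\end{fact}

\begin{proposition}\label{prop:existence}
There is $\rho > 0$ with the following property. Every $K$-tame history has a prolongation to $\R$ which is a $K$-tame solution on each interval $[0, T]$ on which $r \ge 2\rho$ and $|v_i| \le 1/4$.
\end{proposition}

\begin{proof}
Let $\rho \ge 9K$. Choose a Lipschitz function $\chi(X, v_1, v_2) \in [0, 1]$ which equals $1$ if $r \ge 2\rho$ and $\max|v_i| \le 1/4$, and which vanishes if $r \le \rho$ or $\max|v_i| \ge 1/2$. Let $\mathcal{B}$ be the set of $u = (u_1, u_2) \in L^\infty([0, \infty), \R^6)$ with $|u_i| \le K$. It is convex, and it is compact and metrizable in the weak$^*$ topology.

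For $u \in \mathcal{B}$, prolong the history by solving
\[
 \dot{x}_i = v_i, \qquad \dot{v}_i = \chi r^{-2} u_i.
\]
The function $\chi r^{-2}$ is bounded and Lipschitz, so the solution is global and unique. It satisfies $|v_i| \le 1/2$ and $r^2|a_i| \le K$. Collisions may occur, but only where $\chi = 0$, and there we put $\chi\F_i = 0$. Define
\[
 u_i^*(t) :=
 \begin{cases}
 (r^2 \chi\F_i)(t), & \sigma = 0, \\[2pt]
 r(t)^2 \gamma_i(t)^{-3} \int_t^\infty k_i(t, t') \, (\gamma_i^3 \chi\F_i)(t') \, dt', & \sigma = 1.
 \end{cases}
\]

\medskip
\textbf{Step 1. Invariance of $\mathcal{B}$.}
For $\sigma = 0$ use \eqref{eq:selfmap}. For $\sigma = 1$, note that $\gamma_i^3 \le 2$, and that $r(t)/r(t') \le 1 + (t' - t)/\rho$ wherever $\chi(t') \ne 0$. The $k_i$-average of the square of this bound is at most $2$ if $\rho$ is large. Hence $|u_i^*| \le K$.

\medskip
\textbf{Step 2. Continuity.}
Let $u^l \to u$ in $\mathcal{B}$. By the Arzel\`a--Ascoli theorem and uniqueness for the ordinary differential equation, positions and velocities converge locally uniformly. Accelerations converge weakly$^*$. The retarded times converge locally uniformly, and so do their derivatives wherever $r > 0$.

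By \eqref{eq:LW}, $\chi\F_i$ is affine in $a_j(s)$, with coefficients which converge locally uniformly. Pair it with a continuous test function of compact support, and take $s$ as the variable of integration. The factor multiplying $a_j^l(s)$ then converges in $L^1$. Hence $\chi^l\F_i^l \to \chi\F_i$ weakly$^*$. For $\sigma = 1$ the kernels $k_i^l(t, \cdot)$ also converge in $L^1$, so $(u^l)^* \to u^*$ pointwise and boundedly. In both cases $u \mapsto u^*$ is continuous.

\medskip
Let $u = u^*$. On an interval on which $\chi = 1$ we have $a_i = \F_i$ if $\sigma = 0$, and $b_i - \tau_i\gamma_i\dot{b}_i = \gamma_i^3\F_i$ if $\sigma = 1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:spiral}(b)}]
Choose $h_*$ so large that \eqref{eq:regime} implies $r > 2\rho$ and $|v_i| < 1/4$. Take the prolongation from Proposition~\ref{prop:existence}. By Step 4 of the proof of (a), it satisfies \eqref{eq:regime}, and so is a $K$-tame solution, as long as $h \ge h_*$. By \eqref{eq:time} this cannot last forever. Hence $T < \infty$.

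For every such solution, \eqref{eq:ellipse} gives $r(T) \le h_*^2/(1 - e_1)$. In \eqref{eq:time} we may replace the lower limit $h_*$ by $0$, after enlarging $C$. The formula for $T$ then follows from
\[
 \int_0^{h_0} \frac{y^5 \, dy}{(1 - e_0^2 (y/h_0)^3)^{3/2}}
 = \frac{h_0^6}{3} \int_0^1 \frac{z \, dz}{(1 - e_0^2 z)^{3/2}}
 = \frac{2h_0^6}{3\sqrt{1 - e_0^2} \, \bigl(1 + \sqrt{1 - e_0^2}\bigr)^2}. \qedhere
\]
\end{proof}

\subsection{Uniqueness}

As in \cite{Nishiguchi}, we compare only prolongations of a common past. The monotonicity of the retarded time takes the place of smoothness of that past (cf.\ Driver \cite{Driver84}).

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:spiral}(c)}]
Suppose that two solutions agree up to $t_1 \ge 0$ and exist beyond it. For $t$ slightly larger than $t_1$, all retarded times are smaller than $t_1$. Parametrize the $i$-th world line by its retarded time $s$. By \eqref{eq:geometry}, both solutions satisfy
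\[
 \frac{d}{ds} (x_i, v_i) = \frac{1 - \nu \cdot v_j(s)}{1 - \nu \cdot v_i} \, (v_i, \F_i),
 \qquad t = s + |x_i - x_j(s)|.
\]
The right-hand side is a function of $(s, x_i, v_i)$ determined by the common past. It is measurable in $s$ and locally Lipschitz in $(x_i, v_i)$, locally uniformly in $s$. By Gronwall's inequality the solutions agree beyond $t_1$. Hence they agree on their common interval.
\end{proof}

\section{Bound motions and radiation}\label{sec:bound}

In this section $\sigma = 1$, and $N \ge 2$, the masses and the charges are arbitrary. We prove Theorem~\ref{thm:bound}.

\subsection{Limit motions}

Let $x$ be a bound solution. By \eqref{eq:geometry}, all delays for $t \ge 0$ are at most some $R_0$. The function $\F_i$ has the regularity of the delayed accelerations, and \eqref{eq:main} expresses $\dot{b}_i$ by $b_i$ and $\F_i$. By induction, $a_i \in W^{l, \infty}([lR_0, \infty))$ for every $l$.

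Hence every sequence $t_l \to \infty$ has a subsequence along which $x_i(t_l + \cdot) - x_1(t_l)$ converges, with all derivatives, uniformly on compact sets. We call the limits \textit{limit motions}. They are smooth, solve \eqref{eq:main} on $\R$, and obey the same bounds as $x$.

For $u \in \R$ and $\omega \in S^2$, let $t_j(u, \omega)$ be the unique solution of $t_j - \omega \cdot x_j(t_j) = u$. For a source $f$ with locally bounded spatial support put
\[
 \hat{f}(u, \omega) := \int f(u + \omega \cdot p, p) \, dp.
\]
The current $J_j = (J_j^0, \mathbf{J}_j) = q_j (1, v_j(t)) \, \delta(p - x_j(t))$ has $\hat{J}_j = q_j (1, v_j)/(1 - \omega \cdot v_j)$, evaluated at $t_j$. Its radiation amplitude is
\begin{equation}\label{eq:amplitude}
 \Rad_j := \omega \times \partial_u \hat{\mathbf{J}}_j
 = q_j \, \omega \times \frac{(1 - \omega \cdot v_j) a_j + (\omega \cdot a_j) v_j}{(1 - \omega \cdot v_j)^3}.
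\end{equation}
A motion on $\R$ is \textit{non-radiating} if $\sum_j \Rad_j \equiv 0$. This property is Lorentz invariant. Indeed, with $z_j = (t, x_j(t))$ and the null vector $\kappa = (1, \omega)$, it says that
\[
 \kappa \wedge \sum_j \frac{q_j}{\langle \kappa, \dot{z}_j \rangle} \frac{d}{dt} \frac{\dot{z}_j}{\langle \kappa, \dot{z}_j \rangle} = 0
\]
whenever all $\langle \kappa, z_j \rangle$ are equal.

The next proposition rests on Dirac's energy balance \cite{Dirac}. We derive the form we need without using the divergent self-energy.

\begin{proposition}\label{prop:energy}
Every limit motion is non-radiating.
\end{proposition}

\begin{proof}
Fix $t_0$ large. In this proof $O(1)$ means bounded uniformly in $T > t_0 + 2$. Let $\iint$ denote integration in $du \, d\omega$ over the set where $t_0 \le t_1(u, \omega) \le T$. It suffices to prove
\begin{equation}\label{eq:finite}
 \iint \Bigl| \sum_j \Rad_j \Bigr|^2 = O(1).
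\end{equation}
For then the integrals over time windows of fixed length tend to $0$ as the windows move to infinity.

Let $\chi(t)$ be smooth, supported in $[t_0, T]$ and equal to $1$ on $[t_0 + 1, T - 1]$, with derivatives bounded independently of $T$. Multiplying \eqref{eq:main} by $m_i\gamma_i^3 v_i$ gives
\[
 \frac{d}{dt} \Bigl( m_i\gamma_i - \tfrac23 q_i^2 \gamma_i^4 \, v_i \cdot a_i \Bigr)
 = q_i \sum_{j \ne i} v_i \cdot E_j - \tfrac23 q_i^2 \bigl( \gamma_i^4 |a_i|^2 + \gamma_i^6 (v_i \cdot a_i)^2 \bigr).
\]
The quantity differentiated on the left is bounded. By Li\'enard's formula \cite[\S 73]{LL}, the term subtracted on the right equals $\frac{1}{4\pi} \int_{S^2} |\Rad_i|^2 (1 - \omega \cdot v_i) \, d\omega$. Since $du = (1 - \omega \cdot v_i) \, dt_i$ and $|t_i - t_1|$ is bounded, we get
\begin{equation}\label{eq:work}
 \sum_{i \ne j} W_{ij} - \frac{1}{4\pi} \sum_i \iint |\Rad_i|^2 = O(1),
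 \qquad W_{ij} := \int \chi \, q_i \, v_i \cdot E_j \, dt.
\end{equation}

Let $\Dr = \delta(t - |p|)/|p|$ and $\Da = \delta(t + |p|)/|p|$, so that $(\phi_j, A_j) = \Dr * J_j$. Along the $i$-th world line,
\[
 v_i \cdot E_j = -\frac{d\phi_j}{dt} + \partial_t\phi_j - v_i \cdot \partial_t A_j.
\]
The total derivative contributes $O(1)$ to $W_{ij}$. Replacing $J_j$ by $\chi J_j$ changes the integrand by a bounded amount, on a set of bounded length. Thus, with $(\cdot, \cdot)$ the space-time integral of the Minkowski product,
\[
 W_{ij} = (\chi J_i, \partial_t \Dr * \chi J_j) + O(1), \qquad
 W_{ji} = -(\chi J_i, \partial_t \Da * \chi J_j) + O(1).
\]
The second formula follows from the first by transposition. This is justified by mollifying both currents, since each potential is $C^1$ near the other world line.

Integration in polar coordinates shows that
\[
 \Dr - \Da = -\frac{1}{2\pi} \int_{S^2} \delta'(t - \omega \cdot p) \, d\omega.
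\]
After one integration by parts in $u$, we obtain
\[
 W_{ij} + W_{ji} = \frac{1}{2\pi} \int_{S^2} \int_{\R} \bigl\langle \partial_u \widehat{\chi J_i}, \partial_u \widehat{\chi J_j} \bigr\rangle \, du \, d\omega + O(1).
\]
Since $\hat{J}_j^0 - \omega \cdot \hat{\mathbf{J}}_j = q_j$ is constant, we have $\langle \partial_u\hat{J}_i, \partial_u\hat{J}_j \rangle = -\Rad_i \cdot \Rad_j$. Hence $W_{ij} + W_{ji} = -\frac{1}{2\pi} \iint \Rad_i \cdot \Rad_j + O(1)$. Together with \eqref{eq:work}, this is \eqref{eq:finite}.
\end{proof}

\subsection{Two charges}

\begin{lemma}[cf.\ \cite{DeLuca}]\label{lem:two}
Let $N = 2$. A smooth non-radiating motion on $\R$ with bounded distance is, in some inertial frame, a motion along a line.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of pairs $(t_1, t_2)$ for which $z := z_1(t_1) - z_2(t_2)$ is spacelike. It is the open strip between the graphs of the retarded and advanced times, so it is connected. On $\Sigma$ put $W = z \wedge \dot{z}_1 \wedge \dot{z}_2$.

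\medskip
\textbf{Step 1. Where $W \ne 0$, both accelerations vanish.}
Choose the frame in which $z$ lies on the third spatial axis and $v_1$ is parallel to that axis. This is possible because the projection of $\dot{z}_1$ onto $z^\perp$ is timelike. After a rotation, $v_2 = (c, 0, c')$, and $W \ne 0$ means $c \ne 0$.

For $\omega = (\cos\varphi, \sin\varphi, 0)$ the two events have the same $u$, and $\omega \c\cdot v_1 = 0$. Put $\ell = 1 - c\cos\varphi$. By \eqref{eq:amplitude},
\[
 \omega \times \bigl( \ell a_2 + (\omega \cdot a_2) v_2 \bigr) = \ell^3 \, \Pi(\varphi),
\]
where $\Pi$ is a trigonometric polynomial. This identity extends to complex $\varphi$. At the zeros of $\ell$ we have $\cos\varphi = 1/c$, while $\sin\varphi$ takes two opposite nonzero imaginary values. There $\omega \times v_2 \ne 0$, so $\omega \cdot a_2 = 0$. Hence the first two components of $a_2$ vanish.

The identity now reads $\omega \times a_2 = \ell^2\Pi$. Evaluating it at a zero of $\ell$ gives $a_2 = 0$. By symmetry $a_1 = 0$. These conclusions do not depend on the frame.

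\medskip
\textbf{Step 2. Conclusion.}
We have $\partial_{t_1} W = z \wedge \ddot{z}_1 \wedge \dot{z}_2$, and similarly for $t_2$. By Step 1, $W$ is locally constant where it is nonzero. Hence it is constant on $\Sigma$. If $W \ne 0$, both world lines are straight and $v_1 \ne v_2$. This contradicts the bound on the distance.

So $W = 0$, and $z, \dot{z}_1$ span the same plane as $z, \dot{z}_2$. The derivative $\partial_{t_1}(z \wedge \dot{z}_2) = \dot{z}_1 \wedge \dot{z}_2$ is a multiple of $z \wedge \dot{z}_2$. Thus the plane does not depend on $t_1$, and likewise not on $t_2$. Both world lines lie in one timelike affine plane.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:bound}(a)}]
Suppose that a bound solution exists, and take a limit motion. By Proposition~\ref{prop:energy} and Lemma~\ref{lem:two}, it is a motion along a line in some frame. The equations are Lorentz invariant, and the motion is still bound in that frame.

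On a line the second term of $E$ in \eqref{eq:LW} vanishes, and so does $B$. Therefore
\[
 \gamma_1^3 \F_1 = \frac{q_1q_2}{m_1} \, \frac{1 - |w|^2}{R^2 (1 - \nu \cdot w)^2} \, \nu
\]
has a fixed direction and is bounded away from $0$. Let $t_1 \to \infty$ in \eqref{eq:average}. It follows that $b_1 = \frac{d}{dt}(\gamma_1v_1)$ has the same two properties. This contradicts the bound on the speed.
\end{proof}

\subsection{Any number of charges}

\begin{fact}[Holmgren's theorem for the wave equation; a case of {\cite[Theorem 8.6.8]{Hormander}}]\label{fact:Holmgren}
Let $\Omega \subset \R^3$ be an open set containing the segment $[p, p']$, and let $T > |p - p'|$. Let $f$ be a smooth solution of the wave equation on $(t_0 - T, t_0 + T) \times \Omega$. If $f$ vanishes on $(t_0 - T, t_0 + T) \times \mathcal{O}$ for a neighborhood $\mathcal{O}$ of $p'$, then $f(t_0, p) = 0$.
\end{fact}

\begin{lemma}\label{lem:static}
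A smooth non-radiating motion on $\R$ with bounded positions and accelerations is at rest.
\end{lemma}

\begin{proof}
Let $\mathbf{J} = \sum_j \mathbf{J}_j$, and let $B = \Dr * \curl\mathbf{J}$ be the total magnetic field. By assumption,
\[
 \widehat{\curl\mathbf{J}} = -\omega \times \partial_u\hat{\mathbf{J}} = 0.
\]

\medskip
\textbf{Step 1. The field is static far away.}
We use the expansion at null infinity, as in Friedlander \cite{Friedlander}. Let $\Theta(t, p) = \psi(t)\varphi(p)$, where $\varphi$ is smooth and supported in the unit ball, and the Fourier transform of $\psi$ belongs to $C_{\mathrm{c}}^\infty(\R \setminus \{0\})$. Put $f = \Theta * \curl\mathbf{J}$.

Then $\hat{f} = 0$, and $f$ is supported in $|p| \le R_1$, with $R_1$ independent of $\Theta$. In $t$, the function $f$ is entire and bounded on horizontal strips. For $0 < \varepsilon < 1/R_1$,
\[
 \varepsilon^{-1} (\Theta * B)\Bigl( u + \frac{1}{\varepsilon}, \frac{\omega}{\varepsilon} \Bigr)
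 = \int f\Bigl( u + \frac{1 - |\omega - \varepsilon p|}{\varepsilon}, p \Bigr) \frac{dp}{|\omega - \varepsilon p|}
 = \sum_{l \ge 0} f_l(u, \omega) \, \varepsilon^l.
\]
The series converges because $(1 - 2\varepsilon \, \omega \cdot p + \varepsilon^2|p|^2)^{1/2}$ is holomorphic and nonzero for $|\varepsilon| < 1/|p|$. We have $f_0 = \hat{f} = 0$. Each $f_l$ is bounded in $u$, and its Fourier transform in $u$ vanishes near $0$. The wave equation for $\Theta * B$ gives
\[
 2(l + 1) \, \partial_u f_{l + 1} = -\bigl( \Delta_{S^2} + l(l + 1) \bigr) f_l.
\]
If $f_l = 0$, then $f_{l + 1}$ is constant in $u$, and hence zero. So $\Theta * B = 0$ for $|p| > R_1$.

Since $\Theta$ is arbitrary, for such $p$ the bounded function $B(\cdot, p)$ has its spectrum in $\{0\}$. It is therefore constant.

\medskip
\textbf{Step 2. The field is static almost everywhere.}
The set $\Gamma = \bigcup_j x_j(\R)$ has measure zero. Let $p \notin \Gamma$. The radial projection of $\Gamma$ from $p$ is a countable union of Lipschitz curves in $S^2$. Hence some ray from $p$ misses $\Gamma$. Choose $p'$ on this ray with $|p'| > R_1$.

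For any $t_0$ and $T > |p - p'|$, let $\Omega$ be the complement of the compact set $\bigcup_j x_j([t_0 - T, t_0 + T])$. Fact~\ref{fact:Holmgren}, applied to $\partial_t B$, gives $\partial_t B(t_0, p) = 0$. Thus $B(t, p)$ is independent of $t$ for every $p \notin \Gamma$.

\medskip
\textbf{Step 3. The charges are at rest.}
Suppose that $v_j(t_0) \ne 0$, and take a unit vector $\nu \perp v_j(t_0)$. At the points $x_j(s) + (t_0 - s)\nu$, formula \eqref{eq:LW} gives $|B(t_0, \cdot)| \asymp (t_0 - s)^{-2}$ as $s \uparrow t_0$. By continuity, $B(t_0, \cdot)$ is unbounded on $\mathcal{O} \setminus \Gamma$ for every neighborhood $\mathcal{O}$ of $x_j(t_0)$.

For $t \ne t_0$ close to $t_0$, no charge is at the point $x_j(t_0)$. Hence $B(t, \cdot)$ is bounded near that point. This contradicts Step 2.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:bound}(b)}]
By Proposition~\ref{prop:energy} and Lemma~\ref{lem:static}, every limit motion is at rest. Hence $v_i(t) \to 0$ and $a_i(t) \to 0$. Each accumulation point of the positions is a translate of a limit motion. For charges at rest, \eqref{eq:main} is the stated condition of equilibrium.
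\end{proof}

\appendix

\section{Proof of the field expansion}\label{ap:proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:cubic}}]
By scaling and translation, let $r = 1$, $t = 0$, $y_0 = 0$ and $q = 1$. Write $\tilde{y}(t') = Y(\eta t')$. The cubics $Y$ form a bounded family. Put $R(\theta) = |p - Y(\theta)|$. At the event $(\theta/\eta, p)$ the potentials are
\[
 \phi = \frac{1}{R(s)(1 + \eta R'(s))}, \qquad A = \eta Y'(s) \, \phi, \qquad s = \theta - \eta R(s).
\]
They are analytic in $\eta$, $\theta$, $p$ and the coefficients of $Y$, for small $\eta, \theta$ and for $|p|$ near $1$. Lagrange's inversion formula states that, for analytic $f$,
\[
 \frac{f(s)}{1 + \eta R'(s)} = \sum_{l \ge 0} \frac{(-\eta)^l}{l!} \, \partial_\theta^l \bigl( R^l f \bigr)(\theta).
\]
Therefore
\[
 \phi = \frac{1}{R} + \frac{\eta^2}{2} \partial_\theta^2 R - \frac{\eta^3}{6} \partial_\theta^3 R^2 + O(\eta^4),
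 \qquad A = \frac{\eta Y'}{R} - \eta^2 Y'' + O(\eta^3).
\]
The remainders obey the same uniform bounds after one differentiation in $\theta$ or $p$.

Now $E = -\nabla\phi - \eta \, \partial_\theta A$ and $B = \curl A$. We have $\nabla R = n$ and $\nabla R^2 = 2(p - Y)$, and at $R = 1$
\begin{align*}
 \partial_\theta^2 n &= -Y'' + (n \cdot Y'') n - 2(n \cdot Y') Y' + \bigl( 3(n \cdot Y')^2 - |Y'|^2 \bigr) n, \\
 \partial_\theta (Y'/R) &= Y'' + (n \cdot Y') Y'.
\end{align*}
Substituting $w = \eta Y'(0)$, $g = \eta^2 Y''(0)$ and $g' = \eta^3 Y'''(0)$ gives both formulas. The coefficient of $g'$ is $-\frac13 + 1 = \frac23$.
\end{proof}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{BDD} G. Bauer, D.-A. Deckert and D. D\"urr,
\textit{On the existence of dynamics of Wheeler--Feynman electromagnetism}, arXiv:1009.3103.

\bibitem{Bohr} N. Bohr,
\textit{On the constitution of atoms and molecules}, Philos. Mag. \textbf{26} (1913), 1--25.

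\bibitem{Chicone} C. Chicone, S. M. Kopeikin, B. Mashhoon and D. G. Retzloff,
\textit{Delay equations and radiation damping}, Phys. Lett. A \textbf{285} (2001), 17--26.

\bibitem{Darwin} C. G. Darwin,
\textit{The dynamical motions of charged particles}, Philos. Mag. \textbf{39} (1920), 537--551.

\bibitem{DH} D.-A. Deckert and G. Hinrichs,
\textit{Electrodynamic two-body problem for prescribed initial data on the straight line}, arXiv:1507.04991.

\bibitem{DeLuca} J. De Luca,
\textit{Neutral delay and a generalization of electrodynamics}, arXiv:1003.1858.

\bibitem{Dirac} P. A. M. Dirac,
\textit{Classical theory of radiating electrons}, Proc. Roy. Soc. London A \textbf{167} (1938), 148--169.

\bibitem{Driver63} R. D. Driver,
\textit{A two-body problem of classical electrodynamics: the one-dimensional case}, Ann. Physics \textbf{21} (1963), 122--142.

\bibitem{Driver84} R. D. Driver,
\textit{A neutral system with state-dependent delay}, J. Differential Equations \textbf{54} (1984), 73--86.

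\bibitem{Eder} E. Eder,
\textit{Existence, uniqueness and iterative construction of motions of charged particles with retarded interactions}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{39} (1983), 1--27.

\bibitem{Friedlander} F. G. Friedlander,
\textit{On the radiation field of pulse solutions of the wave equation}, Proc. Roy. Soc. London A \textbf{269} (1962), 53--65.

\bibitem{GD} A. Granas and J. Dugundji,
``Fixed Point Theory,'' Springer, New York, 2003.

\bibitem{Hormander} L. H\"ormander,
``The Analysis of Linear Partial Differential Operators I,'' second edition, Springer, Berlin, 1990.

\bibitem{KoS} A. Komech and H. Spohn,
\textit{Long-time asymptotics for the coupled Maxwell--Lorentz equations}, Comm. Partial Differential Equations \textbf{25} (2000), 559--584.

\bibitem{KS} M. Kunze and H. Spohn,
\textit{Post-Coulombian dynamics at order $c^{-3}$}, J. Nonlinear Sci. \textbf{11} (2001), 321--396.

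\bibitem{LL} L. D. Landau and E. M. Lifshitz,
``The Classical Theory of Fields,'' fourth edition, Pergamon, Oxford, 1975.

\bibitem{MNP} J. Mallet-Paret, R. D. Nussbaum and P. Paraskevopoulos,
\textit{Periodic solutions for functional-differential equations with multiple state-dependent time lags}, Topol. Methods Nonlinear Anal. \textbf{3} (1994), 101--162.

\bibitem{Marino} M. Marino,
\textit{The unexpected flight of the electron in a classical hydrogen-like atom}, J. Phys. A \textbf{36} (2003).

\bibitem{Nishiguchi} J. Nishiguchi,
\textit{Theory of well-posedness for delay differential equations via prolongations and $C^1$-prolongations: its application to state-dependent delay}, arXiv preprint, October 2018.

\bibitem{Spohn} H. Spohn,
``Dynamics of Charged Particles and Their Radiation Field,'' Cambridge University Press, Cambridge, 2004.

\bibitem{Synge} J. L. Synge,
\textit{On the electromagnetic two-body problem}, Proc. Roy. Soc. London A \textbf{177} (1940), 118--139.

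\bibitem{Zhdanov} V. I. Zhdanov,
\textit{Convergence of iteration method in the relativistic two-body problem, taking into account the retardation of interactions}, J. Phys. A \textbf{24} (1991).

\end{thebibliography}
\end{document}
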